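\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newcommand*{\C}{\mathbb{C}}
\newcommand*{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\title{Absence of zeros implies polynomial time counting of\\ independent sets on all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the multivariate independence polynomial of an $n$-vertex graph has no zeros in a polydisc centred at the origin. We show that on the polydisc smaller by a factor $1+\delta$ it can be approximated deterministically, with relative error $\eps$, in time $f(\delta)\cdot(n/\eps)^C$. Here $C$ is an absolute constant and nothing is assumed about the degrees. Earlier deterministic algorithms need quasi-polynomial time in this generality. For bounded degree graphs their exponent grows with the degree and with $1/\delta$. As a consequence, absence of zeros near a real interval yields a fully polynomial time approximation scheme for the hard-core model on arbitrary graphs. We also obtain an efficient polynomial time approximation scheme for Shearer's threshold of a graph.
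\end{abstract}

\section{Introduction}

A zero-free region for a partition function has two well known uses. Barvinok's interpolation method~\cite{Bar} turns it into a deterministic approximation algorithm, which by Patel and Regts~\cite{PR} takes polynomial time on bounded degree graphs. Regts~\cite{Reg} showed that it also yields strong spatial mixing, the property behind the algorithm of Weitz~\cite{Wei}. Both algorithms enumerate the local structures on which a marginal probability depends noticeably. They therefore share two defects: the exponent of the running time grows with the maximum degree, and it grows as the zeros come closer.

Better analytic estimates cannot remove these defects, since the range of dependence really does diverge near a zero. In this paper we show that, for the independence polynomial, the first defect can be removed altogether, and the second can be removed throughout the largest zero-free polydiscs.

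\begin{example}[Shearer's region]\label{ex:shearer}
For a graph $G=(V,E)$ and a vector of activities $z\in\C^V$ let
\[
Z_G(z)=\sum_{\substack{I\subseteq V\\ I\text{ independent}}}\prod_{v\in I}z_v .
\]
For positive $z$ this is the partition function of the hard-core model. \emph{Shearer's region} consists of the vectors $x\in[0,\infty)^V$ such that $Z_G(z)\neq 0$ whenever $|z_v|\le x_v$ for all $v$. By Shearer~\cite{She} and Scott and Sokal~\cite{SS}, it is the exact range of validity of the Lov\'asz local lemma for the dependency graph $G$. It is also the exact domain of absolute convergence of the cluster expansion.

If $(1+\delta)(|z_v|)_{v\in V}$ lies in this region and $G$ has $n$ vertices and maximum degree $\Delta$, then Harvey, Srivastava and Vondr\'ak~\cite{HSV} approximate $Z_G(z)$ with relative error $\eps$ in time
\begin{equation}\label{eq:hsv}
\left(\frac{n}{\eps\delta}\right)^{O(\log(\Delta)/\sqrt{\delta})}.
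\end{equation}
This is polynomial only when both $\Delta$ and $1/\delta$ are bounded.
\end{example}

We call $\widehat Z$ an \emph{$\eps$-approximation} of $Z\ne0$ if $\widehat Z=e^{\xi}Z$ with $|\xi|\le\eps$. Throughout, $n=|V|\ge 2$ and $\eps,\delta\in(0,1/2]$.

\subsection{Zero-free polydiscs}

Our main result takes both $\Delta$ and $\delta$ out of the exponent in~\eqref{eq:hsv}.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a deterministic algorithm with the following property. Given $\eps$, $\delta$, a graph $G$ and $z\in\C^V$ such that
\[
Z_G(w)\neq0\quad\text{whenever }|w_v|\le(1+\delta)|z_v|\text{ for all }v\in V,
\]
it computes an $\eps$-approximation of $Z_G(z)$ in time
\[
\exp\big(C\delta^{-1}\log^2(1/\delta)\big)\cdot(n/\eps)^C .
\]
\end{theorem}

So the problem is fixed-parameter tractable in the distance to the zeros. The running time stays polynomial even if this distance tends to zero, as long as $\delta\ge(\log\log n)^2/\log n$.

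The method also locates the zeros. Let $\lambda_G$ be the smallest modulus of a zero of the univariate independence polynomial of $G$. This is Shearer's threshold for the symmetric local lemma on $G$.

\begin{theorem}\label{thm:radius}
There is a deterministic algorithm that computes $\lambda_G$ within a factor $1+\delta$, for any graph $G$, in time $\exp(C\delta^{-1}\log^2(1/\delta))\cdot n^C$, where $C$ is an absolute constant.
\end{theorem}

Applied to line graphs, this approximates the largest root of the matching polynomial of an arbitrary graph. The general method of estimating an extreme root from the first coefficients of a polynomial~\cite{AOSS} uses a logarithmic number of coefficients, and computing these by enumeration takes quasi-polynomial time.

\subsection{Zero-free neighbourhoods of an interval}

Write $\mathcal N([0,1],\rho)$ for the set of complex numbers at distance at most $\rho$ from $[0,1]$. The next theorem uses the kind of hypothesis from which Regts~\cite{Reg} derives strong spatial mixing. We need it only for the graph at hand, and we need no bound on the degrees or on the activities.

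\begin{theorem}\label{thm:interval}
For each $\rho\in(0,1)$ there are a constant $C(\rho)$ and a deterministic algorithm with the following property. Given $\eps$, a graph $G$ and $\lambda\in(0,\infty)^V$ such that $Z_G(t\lambda)\ne0$ for all $t\in\mathcal N([0,1],\rho)$, it computes an $\eps$-approximation of $Z_G(\lambda)$ in time $(n/\eps)^{C(\rho)}$.
\end{theorem}

Here the exponent does depend on the distance to the zeros. We have not been able to remove this dependence outside polydiscs; see Section~\ref{sec:conclude}.

\subsection{Related work}

The closest work is that of Yin and Zhang~\cite{YZ}. They obtain deterministic polynomial time algorithms without a degree bound for several spin systems, including the hard-core model with a fixed slack below the tree uniqueness threshold. They first treat a high-temperature regime, in which the total activity of every neighbourhood is at most a small constant. They then extrapolate, which makes the exponent depend on the slack. We use their technique in an essential way. Lemmas~\ref{lem:compress}--\ref{lem:crude} recast their compression argument for circuits, and Theorem~\ref{thm:interval} is deduced from Theorem~\ref{thm:main} by extrapolation as in their paper.

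Their argument measures errors against the tree recursion with all self-avoidance constraints dropped. Under the hypothesis of Theorem~\ref{thm:main} that majorant can be exponentially large. Nor does shrinking the activities by a constant factor lead to their high-temperature regime: for the star $K_{1,\Delta}$, Shearer's threshold is of order $\log(\Delta)/\Delta$. What is new here is a way to retain some of the constraints without enumerating them (Proposition~\ref{prop:eval}), and a proof that absence of zeros controls the resulting majorant (Lemma~\ref{lem:patch}). Bounding a self-avoiding count by keeping only short-range constraints is an old idea, going back at least to Fisher and Sykes~\cite{FS}.

For recent work on the opposite implication, from correlation decay or couplings to absence of zeros, see~\cite{PRR,SSh}.

\subsection{Overview of proof}

The occupation ratio of a vertex is a sum over labelled trees that satisfy certain avoidance constraints. We compute this sum by a circuit whose gates hold functions of a set of deleted vertices. Each function is stored as a short list, and lists are shortened greedily, with the error measured under a distribution on deleted sets that reflects the influence of the gate on the output.

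Done directly, this gives an error proportional to the weight of \emph{all} trees, including those that violate constraints. We therefore cut the trees into small patches and run the procedure on two levels. The inner level works inside one patch, where we can afford to ignore the constraints in the error bound. It supplies both the lists and the distributions for the outer level. The error of the outer level is proportional to a weight in which every patch with a violated constraint is heavily discounted. Absence of zeros implies that this weight is $O(1/\delta)$.

Section~\ref{sec:tools} collects the tools and Section~\ref{sec:circuits} treats circuits. The three theorems are proved in Section~\ref{sec:ind}. We end with some questions in Section~\ref{sec:conclude}.

\section{Tools}\label{sec:tools}

\subsection{Convention}

Running times count arithmetic operations, comparisons, and evaluations of square roots, exponentials and logarithms. The notation $\mathrm{poly}$ always stands for a polynomial of absolute degree. We fix a linear order on $V$ and write $N[v]$ for the closed neighbourhood of $v$. For $u\in N[v]$ we put
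\[
A_{vu}=\{u'\in N[v]: u'<u\}.
\]
For $P,S\subseteq V$ let $\chi_P(S)=1$ if $P\cap S=\emptyset$, and $\chi_P(S)=0$ otherwise.

In the proofs of Theorems~\ref{thm:radius} and~\ref{thm:interval} we use the following part of~\cite[Theorem 2.10]{SS}.

\begin{theorem}[Scott and Sokal]\label{thm:ss}
Let $x\in[0,\infty)^V$. If $Z_G(-tx)\ne0$ for all $t\in[0,1]$, then $Z_G(z)\neq0$ whenever $|z_v|\le x_v$ for all $v$.
\end{theorem}

\subsection{Ratios and trees}

Let $x\in(0,\infty)^V$ and $0<\gamma\le1/16$. We will work under the assumption
\begin{equation}\label{eq:H}
Z_G(z)\ne0\quad\text{whenever }|z_v|\le e^{4\gamma}x_v\text{ for all }v .
\end{equation}
Setting variables to zero shows that~\eqref{eq:H} passes to induced subgraphs and that $x_v<1$ for all $v$. For $S\subseteq V$ put $\Xi_S(z)=Z_{G-S}(-z)$ and define the \emph{ratio}
\[
\pi_v(S;z)=\chi_{\{v\}}(S)\,\frac{z_v\,\Xi_{S\cup N[v]}(z)}{\Xi_S(z)} .
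\]
Up to signs, this is the ratio studied in~\cite{Reg}. For $v\notin S$ we have $\Xi_S=\Xi_{S\cup\{v\}}-z_v\Xi_{S\cup N[v]}$. Hence, for all $v$ and $S$,
\begin{equation}\label{eq:delete}
\Xi_{S\cup\{v\}}(z)/\Xi_S(z)=1+\pi_v(S;z).
\end{equation}
Deleting the vertices of $N[v]$ in order gives the familiar recursion (cf.~\cite{SS,Wei})
\begin{equation}\label{eq:rec}
\pi_v(S;z)=z_v\,\chi_{\{v\}}(S)\prod_{u\in N[v]}\big(1+\pi_u(S\cup A_{vu};z)\big).
\end{equation}

A \emph{$G$-tree} is a finite rooted tree whose nodes are labelled by vertices of $G$, such that the children of a node labelled $v$ have distinct labels from $N[v]$. It is \emph{admissible} if, whenever a node labelled $v$ has a child labelled $u$, no node in the subtree of that child has its label in $A_{vu}$. We write $|T|$ for the number of nodes of $T$ and $z^T$ for the product of $z_u$ over the labels $u$ of its nodes. Induction on the degree in~\eqref{eq:rec} shows that the Taylor series of the ratio is
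\begin{equation}\label{eq:trees}
\pi_v(S;z)=\sum_T z^T,
\end{equation}
where $T$ ranges over the admissible $G$-trees with root label $v$ and no label in $S$. Under~\eqref{eq:H} the ratio is holomorphic near the closed polydisc, so this series converges absolutely there.

\begin{lemma}\label{lem:ratios}
Assume~\eqref{eq:H} and put $y=e^{2\gamma}x$. For all $v\in V$ the following hold.
\begin{itemize}
\item[(i)] If $|z_u|\le e^{3\gamma}x_u$ for all $u$, then $|\pi_v(S;z)|\le1/\gamma$ and $|1+\pi_v(S;z)|\ge1/2$ for all $S$.
\item[(ii)] $\sum_{u\in N[v]}\pi_u(\emptyset;y)\le\gamma^{-1}\log\big(1/(\gamma x_v)\big)$.
\item[(iii)] $\pi_v(\emptyset;x)\le x_v^{\gamma}/\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) we may assume $v\notin S$. Write $\Xi_S=(1-p)\,\Xi_{S\cup\{v\}}$, where $p$ is $z_v$ times a function of the other variables. If $|p|\ge e^{-\gamma}$, then replacing $z_v$ by $z_v/p$ produces a zero that contradicts~\eqref{eq:H}. So $|p|<e^{-\gamma}$. As $\pi_v=p/(1-p)$ and $1+\pi_v=1/(1-p)$, part (i) follows.

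For $t\le4\gamma$ let $h(t)=\log\Xi_{N[v]}(e^tx)-\log\Xi_\emptyset(e^tx)$, so that $\pi_v(\emptyset;e^tx)=e^tx_ve^{h(t)}$. By (i),
\[
h(3\gamma)\le\log\big(1/(\gamma x_v)\big).
\]
Since $-z_u\,\partial_u\log\Xi_S=\pi_u(S;z)$, we have
\[
h'(t)=\sum_{u\in V}\big(\pi_u(\emptyset;e^tx)-\pi_u(N[v];e^tx)\big).
\]
By~\eqref{eq:trees} this is the total weight of the admissible trees that have a label in $N[v]$. In particular it is at least $\sum_{u\in N[v]}\pi_u(\emptyset;e^tx)$. As $h(t)\to0$ for $t\to-\infty$, we also get $h(t)=\sum_{k\ge1}c_ke^{kt}$ with all $c_k\ge0$.

Thus $h$ is nonnegative and convex, so $\gamma h'(2\gamma)\le h(3\gamma)$. This gives (ii). Moreover $h(0)\le e^{-3\gamma}h(3\gamma)\le(1-\gamma)h(3\gamma)$. Hence $\pi_v(\emptyset;x)\le x_v(\gamma x_v)^{\gamma-1}$, which gives (iii).
\end{proof}

Parts (ii) and (iii) will take the place of a degree bound. A vertex of very small activity can be ignored, and around any other vertex the ratios have a small sum.

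\subsection{Lists and their compression}

A \emph{list} $f$ is a finite family of pairs $(c_i,P_i)$ with $c_i\in\C\setminus\{0\}$ and $P_i\subseteq V$. It represents the function $f(S)=\sum_ic_i\chi_{P_i}(S)$. We write $f^+$ for the list of pairs $(|c_i|,P_i)$, and put $\|f\|=\sum_i|c_i|=f^+(\emptyset)$. There are three operations on lists.
\begin{itemize}
\item The \emph{sum} of lists is their concatenation.
\item The \emph{product} of two lists has a pair $(cc',P\cup P')$ for each pair $(c,P)$ of the first and each pair $(c',P')$ of the second.
\item The \emph{restriction} $R_Af$ is obtained by deleting the pairs with $P_i\cap A\ne\emptyset$, so that $(R_Af)(S)=f(S\cup A)$.
\end{itemize}
These operations commute with $f\mapsto f^+$, and restriction distributes over sums and products. We compare two lists by
\[
d(f,g;S)=\max\big\{|f(S)-g(S)|,\ |f^+(S)-g^+(S)|\big\}.
\]

For a measure $\nu$ on the subsets of $V$ let $\widehat\nu(P)=\int\chi_P\,d\nu$. A \emph{probe} is such a measure of total mass at most $1$. A \emph{query of precision $\eta$} to $\nu$ names a set $P$ and returns $\widehat\nu(P)$ with additive error at most $\eta$.

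The next lemma is a greedy form of Maurey's empirical method~\cite{Pis}, as used in~\cite{YZ}.

\begin{lemma}\label{lem:compress}
Given a list $f$ of length $L$, a probe $\nu$ and $\eta\in(0,1)$, one can find a list $g$ of length at most $\lceil9/\eta^2\rceil$ with
\[
\|g\|\le\|f\|\qquad\text{and}\qquad\int d(f,g;S)\,d\nu(S)\le\eta\|f\| ,
\]
using $\mathrm{poly}(nL/\eta)$ steps and queries of precision $\Omega(\eta^2)$.
\end{lemma}

\begin{proof}
We may assume $\|f\|=1$. Put $J=\lceil9/\eta^2\rceil$ and $\omega_i=c_i/|c_i|$. In $L^2(\nu;\C^2)$ consider the vectors $\phi_i=(\omega_i\chi_{P_i},\chi_{P_i})$ and $\psi_i=\phi_i-\sum_j|c_j|\phi_j$. Then $\|\psi_i\|_2^2\le8$ and $\sum_i|c_i|\psi_i=0$. We have $\langle\phi_i,\phi_j\rangle=(\omega_i\overline{\omega_j}+1)\,\widehat\nu(P_i\cup P_j)$. So queries of precision $1/(32J)$ determine each $\langle\psi_i,\psi_j\rangle$ within $1/(4J)$.

We choose indices $i_1,\dots,i_J$ one at a time. Let $r$ be the sum of the vectors $\psi_i$ chosen so far. We know each $\Re\langle r,\psi_i\rangle$ within $1/4$, and at least one of these numbers is nonpositive. The index with the smallest estimate therefore satisfies $\Re\langle r,\psi_i\rangle\le1/2$, and choosing it increases $\|r\|_2^2$ by at most $9$. At the end $\|r/J\|_2\le3/\sqrt J\le\eta$. Let $g$ consist of the pairs $(\omega_{i_j}/J,P_{i_j})$. Then $r/J=(g-f,\,g^+-f^+)$, and the Cauchy--Schwarz inequality finishes the proof.
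\end{proof}

\section{Evaluating circuits of lists}\label{sec:circuits}

\subsection{Circuits, checkpoints and blocks}

A \emph{circuit} is a finite acyclic network of gates, all leading to one output gate $o$. A gate is a leaf holding a single pair $(c,P)$, a sum of one or more gates, a product of two gates, or a restriction $R_A$ of one gate. Each gate $\tau$ defines a list $f_\tau$, which may be exponentially long. When a construction produces an empty sum, we delete it together with the gates that thereby become zero or unused.

A \emph{parse tree} at $\tau$ is obtained by unfolding the circuit from $\tau$, keeping one input of each sum and all inputs of the other gates. Its \emph{weight} is the product of the numbers $|c|$ at its leaves. We say that the circuit has \emph{size} at most $s$ if $s$ bounds $n$, the number of gates and wires, and the number of nodes of every parse tree. Let $k_\tau\in[1,s]$ be the largest number of leaves of a parse tree at $\tau$.

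Now fix a set of gates, called \emph{checkpoints}, that contains $o$. A \emph{block} $B$ at a checkpoint $\tau$ is obtained by unfolding from $\tau$ in the same way, but stopping whenever another checkpoint is reached. The places where we stop are the \emph{ports} of $B$. The gate $\tau$ belongs to $B$, while the checkpoints at the ports do not. For a port $p$, let $\sigma(p)$ be the checkpoint found there. Let $A(p)$ be the union of the sets $A$ over the restrictions $R_A$ of $B$ that lie above $p$. Let $c(B)$ be the product of the coefficients, and $P(B)$ the union of the sets, held by the leaves belonging to $B$.

We call $B$ \emph{void} if it contains a restriction $R_A$ and, below it, a leaf $(c,P)$ with $P\cap A\ne\emptyset$. If lists $g=(g_\sigma)$ are substituted at the ports, then the gate $\tau$ computes
\[
\Gamma_\tau(g)=\sum_{B\text{ not void}}c(B)\,\chi_{P(B)}\prod_{p}R_{A(p)}\,g_{\sigma(p)} .
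\]
In particular $f_\tau=\Gamma_\tau(f)$. For positive numbers $t=(t_\sigma)$ indexed by the checkpoints we put
\[
t(B)=|c(B)|\prod_pt_{\sigma(p)},\qquad m_\tau(t)=\sum_{B\text{ not void}}t(B),\qquad M_\tau(t)=\sum_{B}t(B).
\]
In all these sums $B$ ranges over the blocks at $\tau$.

Every parse tree at $o$ decomposes into blocks. For $\zeta\in(0,1]$ we define the \emph{discounted weight} of the circuit by
\[
W_\zeta=\sum_{\text{parse trees at }o}\text{weight}\cdot\zeta^{\text{number of void blocks}} .
\]
Thus $W_1$ is the total weight of all parse trees. The aim of this section is the following result.

\begin{proposition}\label{prop:eval}
Given a circuit of size at most $s$ with a set of checkpoints, and $\zeta,\eta\in(0,1)$, one can compute in time $\mathrm{poly}(s/(\zeta\eta))$ a number in $[W_\zeta,eW_\zeta]$, and a number within $\eta W_\zeta$ of $f_o(\emptyset)$.
\end{proposition}

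\subsection{Propagation of errors}

Suppose that $t_\tau\ge m_\tau(t)$ for all checkpoints $\tau$. For checkpoints $\tau$ and $\sigma$ we define a measure on the subsets of $V$ by
\[
\kappa_{\tau\sigma}=\sum_{B\text{ at }\tau\text{ not void}}\ \sum_{p:\,\sigma(p)=\sigma}\frac{k_\sigma\,t(B)}{k_\tau\,t_\tau}\,\mathbf 1_{A(p)},
\]
where $\mathbf 1_A$ is the unit mass at $A$. In every block at $\tau$ we have $\sum_pk_{\sigma(p)}\le k_\tau$. Hence $\sum_\sigma\kappa_{\tau\sigma}$ has mass at most $1$.

Given a probe $\nu$, consider the killed Markov chain that starts at $(o,S)$ with $S$ drawn from $\nu$, and moves from $(\tau,S)$ to $(\sigma,S\cup A)$ with probability $\kappa_{\tau\sigma}(\{A\})$. It visits each checkpoint at most once. Let $\nu_\sigma(\{S\})$ be the probability that it visits $(\sigma,S)$. Then each $\nu_\sigma$ is a probe and $\nu_o=\nu$. Since $\chi_P(S\cup A)=\chi_P(S)\chi_P(A)$,
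\begin{equation}\label{eq:probe}
\widehat\nu_\sigma(P)=\sum_\tau\widehat\nu_\tau(P)\,\widehat\kappa_{\tau\sigma}(P)\qquad(\sigma\ne o).
\end{equation}

\begin{lemma}\label{lem:propagate}
Suppose that lists $g_\tau$ satisfy $\|g_\tau\|\le t_\tau$ and $\int d(g_\tau,\Gamma_\tau(g);S)\,d\nu_\tau\le\eta t_\tau$ at every checkpoint $\tau$. Then $\int d(g_o,f_o;S)\,d\nu\le\eta s^2t_o$.
\end{lemma}

\begin{proof}
By induction, $\|f_\tau\|\le m_\tau(t)\le t_\tau$. So the functions $f_\sigma$, $f_\sigma^+$, $g_\sigma$ and $g_\sigma^+$ are bounded by $t_\sigma$. Exchanging the factors of each product one at a time gives
\[
d(\Gamma_\tau(g),\Gamma_\tau(f);S)\le\sum_{B\text{ not void}}\sum_p\frac{t(B)}{t_{\sigma(p)}}\,d\big(g_{\sigma(p)},f_{\sigma(p)};S\cup A(p)\big).
\]
With $E_\tau(S)=d(g_\tau,f_\tau;S)/(k_\tau t_\tau)$, the triangle inequality now yields
\[
E_\tau(S)\le\frac{d(g_\tau,\Gamma_\tau(g);S)}{t_\tau}+\sum_\sigma\int E_\sigma(S\cup A)\,d\kappa_{\tau\sigma}(A).
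\]
Integrating against $\nu_\tau$ and summing over $\tau$, we get
\[
\sum_\tau\int E_\tau\,d\nu_\tau\le s\eta+\sum_{\sigma\ne o}\int E_\sigma\,d\nu_\sigma .
\]
Hence $\int E_o\,d\nu\le s\eta$, and the lemma follows because $k_o\le s$.
\end{proof}

\subsection{The inner level}

\begin{lemma}\label{lem:crude}
Given a circuit of size at most $s$, a probe $\nu$ and $\eta\in(0,1)$, one can find a list $g$ with
\[
\int d(g,f_o;S)\,d\nu\le\eta W_1\qquad\text{and}\qquad\big|\,\|g\|-\|f_o\|\,\big|\le\eta W_1,
\]
using $\mathrm{poly}(s/\eta)$ steps and queries to $\nu$ of precision $1/\mathrm{poly}(s/\eta)$.
\end{lemma}

\begin{proof}
Make every gate a checkpoint. Each block then consists of one gate, so no block is void. Let $t_\tau$ be the total weight of the parse trees at $\tau$. Then $t_\tau=m_\tau(t)$ and $t_o=W_1$. The numbers $t_\tau$ and $k_\tau$ and the measures $\kappa_{\tau\sigma}$ can be computed exactly.

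Start the Markov chain from the probe $\nu'=(\nu+\mathbf 1_\emptyset)/2$. By~\eqref{eq:probe}, $\widehat\nu_\tau(P)$ equals $\widehat{\nu'}(P)$ times an easily computed number in $[0,1]$. So we can answer queries to every $\nu_\tau$.

Working upwards from the leaves, let $g_\tau$ be the compression of $\Gamma_\tau(g)$ given by Lemma~\ref{lem:compress}, with probe $\nu_\tau$ and accuracy $\eta/(2s^2)$. Then $\|g_\tau\|\le\|\Gamma_\tau(g)\|\le t_\tau$, and all lists that occur have length $\mathrm{poly}(s/\eta)$. Lemma~\ref{lem:propagate} gives $\int d(g_o,f_o;S)\,d\nu'\le\eta W_1/2$. This implies both claims for $g=g_o$, because $|\,\|g_o\|-\|f_o\|\,|\le d(g_o,f_o;\emptyset)$.
\end{proof}

\subsection{The outer level}

\begin{proof}[Proof of Proposition~\ref{prop:eval}]
For a checkpoint $\tau$, let $C_\tau$ be the part of the circuit formed by the gates that belong to blocks at $\tau$. Its inputs are other checkpoints. We apply Lemma~\ref{lem:crude} to circuits derived from $C_\tau$ in three ways. Put
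\[
\theta=\frac1{4s},\qquad \mu_\tau(t)=(1-\zeta)\,m_\tau(t)+\zeta M_\tau(t).
\]
Then $m_\tau(t)\le\mu_\tau(t)$ and $M_\tau(t)\le\mu_\tau(t)/\zeta$.

\medskip\noindent\emph{Step 1: the numbers $t_\tau$.}
We define them upwards from the leaves. Replace each input $\sigma$ of $C_\tau$ by the leaf $(t_\sigma,\emptyset)$. The resulting circuit has total weight $M_\tau(t)$, which we compute exactly, and its output has norm $m_\tau(t)$. Lemma~\ref{lem:crude}, with the zero probe and accuracy $\theta\zeta$, therefore determines $\mu_\tau(t)$ with relative error at most $\theta$. Let $t_\tau$ be this estimate multiplied by $(1+\theta)/(1-\theta)$. Then
\begin{equation}\label{eq:t}
(1+\theta)\mu_\tau(t)\le t_\tau\le e^{1/s}\mu_\tau(t).
\end{equation}
The polynomial $\mu_\tau$ counts void blocks with a factor $\zeta$ and all other blocks with a factor $1$. A parse tree has at most $s$ blocks, so expanding~\eqref{eq:t} recursively gives $W_\zeta\le t_o\le eW_\zeta$. This is the first number required.

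\medskip\noindent\emph{Step 2: the probes.}
By~\eqref{eq:t} we have $t_\tau\ge m_\tau(t)$. Let $\nu_\tau$ be the probes obtained from $\nu=\mathbf 1_\emptyset$. We claim that a query of precision $\alpha$ to any $\nu_\tau$ can be answered in time $\mathrm{poly}(s/(\zeta\alpha))$.

Fix $P$, $\tau$ and $\sigma$. Then
\[
\widehat\kappa_{\tau\sigma}(P)=\frac{k_\sigma}{k_\tau t_\tau}\sum_{B\text{ not void}}t(B)\cdot\big|\{p:\sigma(p)=\sigma,\ A(p)\cap P=\emptyset\}\big| .
\]
Take the circuit used for $\tau$ in Step~1 and add a marked copy $a'$ of each gate $a$, by the following rules.
\begin{itemize}
\item The marked copy of the input $\sigma$ is the leaf $(t_\sigma,\emptyset)$. The marked copy of any other input or leaf is zero.
\item The marked copy of a sum is the sum of the marked copies, and $(a_1a_2)'=a_1'a_2+a_1a_2'$.
\item $(R_Aa)'=R_Aa'$ if $A\cap P=\emptyset$, and $(R_Aa)'$ is zero otherwise.
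\end{itemize}
The parse trees at $\tau'$ correspond to the pairs $(B,p)$ with $\sigma(p)=\sigma$ and $A(p)\cap P=\emptyset$, and have weight $t(B)$. So the sum in the formula above is the norm of the list at $\tau'$. The total weight at $\tau'$ is at most $sM_\tau(t)\le st_\tau/\zeta$. Lemma~\ref{lem:crude}, again with the zero probe, gives $\widehat\kappa_{\tau\sigma}(P)$ within $\alpha/s^2$ in the claimed time.

Now evaluate~\eqref{eq:probe} with these estimates, truncating each result to $[0,1]$. The errors $e_\sigma$ satisfy $e_\sigma\le\alpha/s+\sum_\tau e_\tau\widehat\kappa_{\tau\sigma}(P)$. The matrix $(\widehat\kappa_{\tau\sigma}(P))$ is substochastic and acyclic, so the paths between any two checkpoints have total weight at most $1$. Hence $e_\sigma\le\alpha$, which proves the claim.

\medskip\noindent\emph{Step 3: the lists.}
Put $\beta=\eta/(6s^2)$, so that $\beta\le\theta$. Working upwards, we construct lists $g_\tau$ of length at most $\lceil9/\beta^2\rceil$ with $\|g_\tau\|\le t_\tau$.

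Substitute the lists already constructed, written as sums of leaves, for the inputs of $C_\tau$. This gives a circuit of size $\mathrm{poly}(s/\eta)$ with output $\Gamma_\tau(g)$. Its total weight is at most $M_\tau(t)\le\mu_\tau(t)/\zeta$. Lemma~\ref{lem:crude}, with probe $\nu_\tau$ and accuracy $\beta\zeta$, returns a list $h$ with
\[
\int d(h,\Gamma_\tau(g);S)\,d\nu_\tau\le\beta t_\tau,\qquad \|h\|\le m_\tau(t)+\beta\mu_\tau(t)\le t_\tau ,
\]
where we used~\eqref{eq:t}. Let $g_\tau$ be the compression of $h$ given by Lemma~\ref{lem:compress}, with probe $\nu_\tau$ and accuracy $\beta$. It has the required length and norm.

Lemma~\ref{lem:propagate} applies with $2\beta$ in place of $\eta$ and gives
\[
|g_o(\emptyset)-f_o(\emptyset)|\le2\beta s^2t_o\le\eta W_\zeta .
\]
Step~3 makes $\mathrm{poly}(s/(\zeta\eta))$ queries, each of inverse polynomial precision. Step~2 answers them without making further queries. So the total time is $\mathrm{poly}(s/(\zeta\eta))$.
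\end{proof}

\section{The independence polynomial}\label{sec:ind}

\subsection{A circuit for the ratio}

Fix an integer $b\ge2$. In a $G$-tree we define the \emph{residual size} $r(a)$ of a node $a$, upwards from the leaves, by
\[
r(a)=1+\sum_{\substack{a'\text{ child of }a\\ r(a')<b}}r(a').
\]
A node $a$ is \emph{big} if $r(a)\ge b$ or if $a$ is the root. A \emph{patch} is a connected component of the nodes that are not big. The number of nodes of a patch is the residual size of its top node, so it is less than $b$.

Consider a patch whose top node has label $u$ and a parent with label $v$. We call the patch \emph{good} if it is itself an admissible $G$-tree and has no label in $A_{vu}$, and \emph{bad} otherwise. Let $\mathrm{bad}(T)$ be the number of bad patches of $T$. An admissible tree has no bad patches.

\begin{lemma}\label{lem:circuit}
Let $v\in V$, let $K\ge1$ be an integer, and let $z\in(\C\setminus\{0\})^V$. Put $x_u=|z_u|$. In time $\mathrm{poly}(nK)$ one can construct a circuit of size $\mathrm{poly}(nK)$, with a set of checkpoints, such that
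\[
f_o(\emptyset)=\sum_{T\text{ admissible}}z^T\qquad\text{and}\qquad W_\zeta=\sum_Tx^T\zeta^{\mathrm{bad}(T)}.
\]
Both sums range over $G$-trees with root label $v$ and at most $K$ nodes.
\end{lemma}

\begin{proof}
We define gates $F[w,k,j]$, for $w\in V$ and $1\le j\le k\le K$, by comparing coefficients in the following identity in formal variables $X$ and $Y$, taken modulo $X^{K+1}$:
\[
\sum_{k,j}F[w,k,j]X^kY^j=z_w\chi_{\{w\}}XY\prod_{u\in N[w]}\Big(1+\sum_{k,j}R_{A_{wu}}F[u,k,j]\,X^kY^{j^*}\Big).
\]
Here $j^*=j$ if $j<b$ and $j^*=0$ otherwise, and $1$ stands for the leaf $(1,\emptyset)$. The coefficient of $X^k$ on the right involves only gates with second index less than $k$. We compute it by multiplying in the factors one at a time. Each triple $(w,k,j)$ gets its own copy of this computation, including its own restriction gates. One further copy computes the output $o$, which is the sum of all coefficients of the right-hand side for $w=v$.

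The parse trees at $F[w,k,j]$ correspond to the $G$-trees $T$ with $k$ nodes whose root has label $w$ and residual size $j$. The parse tree of $T$ has weight $x^T$ and $\mathrm{poly}(nK)$ nodes. It survives all restrictions exactly when $T$ is admissible. This gives the formula for $f_o(\emptyset)$.

As checkpoints we take $o$, the gates $F[w,k,j]$ with $j\ge b$, and the restriction gates in the copies that compute these gates. The parse tree of $T$ then has three kinds of blocks.
\begin{itemize}
\item Each big node gives a block that contains no restriction.
\item Each edge between two big nodes gives a block that contains no leaf.
\item Each patch gives a block, made of the restriction on the edge entering the patch and the gates of the nodes in the patch.
\end{itemize}
Blocks of the first two kinds are never void. A block of the third kind is void exactly when the patch is bad. This gives the formula for $W_\zeta$.
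\end{proof}

\subsection{Absence of zeros bounds the discounted weight}

The discounted weight ignores all constraints between different patches. The next lemma shows that the slack in~\eqref{eq:H} pays for this.

\begin{lemma}\label{lem:patch}
Assume~\eqref{eq:H} and put $y=e^{2\gamma}x$. Let $D\ge1$ satisfy $\sum_{u\in N[w]}\pi_u(\emptyset;y)\le D$ for all $w\in V$, and set
\[
b=\big\lceil\gamma^{-1}\log(eD/\gamma)\big\rceil,\qquad\zeta=(4D)^{-b}.
\]
Then $\sum_Tx^T\zeta^{\mathrm{bad}(T)}\le e/\gamma$, where $T$ ranges over all $G$-trees with a given root label.
\end{lemma}

\begin{proof}
Write $r(T)$ for the residual size of the root of $T$. Let
\[
U_v(K)=\sum_Tx^T\zeta^{\mathrm{bad}(T)}e^{\gamma r(T)},
\]
where $T$ ranges over the $G$-trees with root label $v$ and at most $K$ nodes. We show by induction on $K$ that $U_v(K)\le e\,\pi_v(\emptyset;y)$ for all $v$. By Lemma~\ref{lem:ratios}(i) this suffices. The case $K=0$ is trivial.

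Let $T_0$ consist of the root of $T$ and the patches attached to the root. Then $|T_0|=r(T)$. The tree $T$ arises from $T_0$ by attaching subtrees $T'$ with $r(T')\ge b$. The patches of $T$ are those of $T_0$ together with those of the subtrees $T'$, and a patch is bad in $T$ exactly when it is bad in its own part.

For a given root label $u$, the sum of $x^{T'}\zeta^{\mathrm{bad}(T')}$ over the possible subtrees $T'$ is at most
\[
e^{-\gamma b}U_u(K-1)\le e^{1-\gamma b}\pi_u(\emptyset;y).
\]
The subtrees attached to one node have distinct root labels. So all choices at a node of $T_0$ labelled $w$ together contribute a factor of at most
\[
\prod_{u\in N[w]}\big(1+e^{1-\gamma b}\pi_u(\emptyset;y)\big)\le\exp\big(e^{1-\gamma b}D\big)\le e^\gamma .
\]
It follows that
\[
U_v(K)\le\sum_{T_0}y^{T_0}\zeta^{\mathrm{bad}(T_0)}\le y_v\prod_{u\in N[v]}\big(1+\pi_u(A_{vu};y)+\zeta q_u\big).
\]
Here we used~\eqref{eq:trees} for the good patches, and $q_u$ is the sum of $y^{T''}$ over all $G$-trees $T''$ with root label $u$ and fewer than $b$ nodes.

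There are at most $4^j$ plane trees with $j$ nodes. Also $\sum_{u\in N[w]}y_u\le D$ for every $w$, because $y_u\le\pi_u(\emptyset;y)$. Hence $\sum_{u\in N[v]}q_u\le\sum_{j<b}(4D)^j\le1/\zeta$. By~\eqref{eq:rec} we conclude that
\[
U_v(K)\le\exp\Big(\zeta\sum_{u\in N[v]}q_u\Big)\cdot y_v\prod_{u\in N[v]}\big(1+\pi_u(A_{vu};y)\big)\le e\,\pi_v(\emptyset;y).\qedhere
\]
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We delete the vertices with $z_v=0$, and put $x_v=|z_v|$ and $\gamma=\delta/8$. Then~\eqref{eq:H} holds. The hypothesis is unchanged if $z$ is replaced by $-z$, so it suffices to approximate $\Xi_\emptyset(z)$.

Call a vertex $v$ \emph{light} if $x_v^\gamma\le\gamma\eps/(8n)$. List the vertices as $v_1,v_2,\dots$ with the light ones first, and let $S_i=\{v_1,\dots,v_{i-1}\}$. By~\eqref{eq:delete},
\[
1/\Xi_\emptyset(z)=\prod_i\big(1+\pi_{v_i}(S_i;z)\big).
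\]
By Lemma~\ref{lem:ratios}(i) each factor has modulus at least $1/2$. It is therefore enough to find each ratio with additive error at most $\eps/(8n)$. If $v_i$ is light, then the estimate $0$ will do, by~\eqref{eq:trees} and Lemma~\ref{lem:ratios}(iii).

Otherwise we work in the graph $G-S_i$, which satisfies~\eqref{eq:H} and has no light vertices. By Lemma~\ref{lem:ratios}(ii), Lemma~\ref{lem:patch} applies to this graph with
\[
D=2\gamma^{-2}\log\big(8n/(\gamma\eps)\big).
\]
Let $b$ and $\zeta$ be as in that lemma, and put $K=\lceil\gamma^{-1}\log(16n/(\gamma\eps))\rceil$. By Lemma~\ref{lem:ratios}(i), applied at $e^{3\gamma}x$, the trees with more than $K$ nodes contribute at most $e^{-3\gamma K}/\gamma\le\eps/(16n)$ in absolute value to~\eqref{eq:trees}. The sum over the remaining trees is $f_o(\emptyset)$ for the circuit of Lemma~\ref{lem:circuit}, and $W_\zeta\le e/\gamma$. Proposition~\ref{prop:eval}, with $\eta=\gamma\eps/(16en)$, computes this sum within $\eps/(16n)$.

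The total time is $\mathrm{poly}(n/(\eps\delta\zeta))$. With $\ell=\log(n/\eps)$ we have
\[
\log(1/\zeta)=b\log(4D)=O\big(\delta^{-1}\log^2(\ell/\delta)\big).
\]
If $\ell\le\delta^{-2}$, this is $O(\delta^{-1}\log^2(1/\delta))$. Otherwise it is $O(\sqrt\ell\,\log^2\ell)=O(\ell)$. In both cases we obtain the stated running time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
Let $r_1,r_2,\dots$ be the zeros of the univariate polynomial $Z_G(-t)$. There are at most $n$ of them, and by Theorem~\ref{thm:ss} we may take $r_1=\lambda_G$. The product of their moduli is at most $1$, so $\lambda_G\le1$. For $0\le t<1/n$ the terms of $Z_G(-t)$ alternate in sign and decrease in modulus, so $\lambda_G\ge1/n$.

Put $\gamma=\delta/8$ and $D=\gamma^{-1}\log(n/\gamma)$, and take $b$ and $\zeta$ as in Lemma~\ref{lem:patch}. Let $m$ be the least integer with $e^{\gamma m}>e^2n/\gamma$, and put $K=2nm$. For $\lambda\ge1/n$ we perform the following test. Give every vertex the activity $x=e^\gamma\lambda$. For each $v$, compute a number in $[W_\zeta,eW_\zeta]$ for the circuit of Lemma~\ref{lem:circuit}, and let $H(\lambda)$ be the sum of these numbers. Proposition~\ref{prop:eval} needs no hypothesis on the zeros for this.

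If $\lambda_G>e^{5\gamma}\lambda$, then~\eqref{eq:H} holds by Theorem~\ref{thm:ss}. Lemmas~\ref{lem:ratios}(ii) and~\ref{lem:patch} then give $H(\lambda)\le e^2n/\gamma$.

Suppose instead that $\lambda_G\le\lambda$. Let $N_k$ be the number of admissible $G$-trees with $k$ nodes. By~\eqref{eq:trees} we have $\sum_kN_kt^k=-t\frac{d}{dt}\log Z_G(-t)$ near $0$, so $N_k=\sum_ir_i^{-k}$. Consider
\[
\Phi(\omega)=\Re\sum_{j=1}^{2n}\Big(1-\frac{j}{2n+1}\Big)\omega^j .
\]
We have $\Phi(1)=n$. By positivity of the Fej\'er kernel, $\Phi\ge-1/2$ on the unit circle, and hence on the unit disc. Therefore
\[
\sum_{j=1}^{2n}N_{jm}\lambda_G^{jm}\ge\sum_i\Phi\big((\lambda_G/r_i)^m\big)\ge n-\frac{n-1}2\ge1 .
\]
Admissible trees have no bad patches, so $H(\lambda)\ge\sum_{k\le K}N_kx^k\ge e^{\gamma m}>e^2n/\gamma$.

We run the test for $\lambda=e^{i\gamma}/n$, $i=0,1,\dots$, and output the first $\lambda$ with $H(\lambda)>e^2n/\gamma$. It satisfies $e^{-\gamma}\lambda\le\lambda_G\le e^{5\gamma}\lambda$, and $e^{5\gamma}\le1+\delta$. There are $O(\gamma^{-1}\log n)$ tests, and the time for each is bounded as in the previous proof.
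\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
By Theorem~\ref{thm:ss}, $Z_G$ has no zeros in the closed polydisc with radii $\rho\lambda_v$. So Theorem~\ref{thm:main}, with $\delta=1/2$, gives an $\eta$-approximation of $Z_G(t\lambda)$ in time $\mathrm{poly}(n/\eta)$ whenever $|t|\le\rho/2$.

By~\cite[Lemma 2.2.3]{Bar} there are a number $R>1$ and a polynomial $\varphi$, depending only on $\rho$, such that $\varphi(0)=0$, $\varphi(1)=1$, and $\varphi$ maps the disc $|w|\le R$ into $\mathcal N([0,1],\rho)$. The polynomial $Q(w)=Z_G(\varphi(w)\lambda)$ has degree $q\le n\deg\varphi$ and no zeros in this disc. Hence $\log Q(w)=\sum_{j\ge1}a_jw^j$ with $|a_j|\le qR^{-j}$. For a suitable $N=O_\rho(\log(n/\eps))$, the sum $a_1+\dots+a_N$ is within $\eps/2$ of $\log Z_G(\lambda)$.

Choose $r\in(0,1/2]$, depending only on $\rho$, such that $|\varphi(w)|\le\rho/2$ for $|w|\le r$. On this disc $|(\log Q)'|\le2q$. So for $\eta\le1/2$ we can compute $\log Q(w)$ within $\eta$ there: the correct branch is found by moving from $0$ to $w$ in steps of length at most $1/(4q)$. For $J>N$, $\omega=e^{2\pi i/J}$ and $1\le j\le N$,
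\[
\Big|\frac1J\sum_{l=0}^{J-1}\omega^{-lj}\log Q(r\omega^l)-a_jr^j\Big|\le\sum_{k\ge J}|a_k|r^k\le2qr^J .
\]
We thus obtain each $a_j$ within $r^{-N}(\eta+2qr^J)$. Take $\eta=\eps r^N/(4N)$, and take $J=O_\rho(\log(n/\eps))$ so large that $2qr^J\le\eta$. The errors in $a_1,\dots,a_N$ then add up to at most $\eps/2$. Since $1/\eta=(n/\eps)^{O_\rho(1)}$, the theorem follows.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

The proof of Theorem~\ref{thm:main} uses two properties of the model. The ratios are absolutely convergent sums over trees, and the only effect of deleting vertices is to remove some of these trees. Section~\ref{sec:circuits} does not refer to the independence polynomial, so it may be useful for other expansions with these properties.

Absolute convergence fails outside Shearer's region. This is why Theorem~\ref{thm:interval} needs extrapolation, and why its exponent depends on $\rho$. In particular, our results do not give a polynomial time algorithm for counting the matchings of an arbitrary graph, where the zeros can be at distance of order $1/\Delta$ from the origin; see~\cite{BGKNT,YZ}.

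\begin{question}
Can the running time in Theorem~\ref{thm:interval} be improved to $f(\rho)\cdot(n/\eps)^C$ with an absolute constant $C$? We do not know this even for bounded degree graphs and activities below the tree uniqueness threshold.
\end{question}

In Theorem~\ref{thm:main}, the only superpolynomial dependence on $1/\delta$ comes from the crude bound $(4D)^b$ on the weight of a single patch.

\begin{question}
Is there a deterministic algorithm as in Theorem~\ref{thm:main} whose running time is polynomial in $n$, $1/\eps$ and $1/\delta$?
\end{question}

\end{document}
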